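# Not every abstract Witt ring is the Witt ring of a field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Marshall's realization problem in the negative, both for abstract Witt rings and for spaces of orderings. The counterexamples are countable. We then show that the axioms cannot be repaired: Witt rings of fields have no axiomatization in first-order logic or in any infinitary logic $L_{\infty\kappa}$. We also determine the torsion annihilator ideal of every field, which De Wannemacker left open.

## 1. Introduction

All fields have characteristic different from 2. Following Lewis and Ongenae–Van Geel, De Wannemacker [DW] determined the polynomials that vanish on the torsion part $I_t$ of the fundamental ideal $I\subset W(F)$, under a non-vanishing hypothesis. Theorem C removes the hypothesis by a formal calculation. Our main subject is the larger question behind that work: *which laws do Witt rings satisfy, and do those laws characterize them?*

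The standard proposed answer is Marshall's [M1]. A **quaternionic structure** consists of a group $G$ of exponent at most 2, an element $-1\in G$, and a map $q$ from $G\times G$ to a pointed set, such that:

- **(Q1)** $q(a,b)=q(b,a)$ and $q(a,-a)=0$.
- **(Q2)** $q(a,b)=q(a,c)$ if and only if $q(a,bc)=0$.
- **(Q3)** If $q(a,b)=q(c,d)$, then $q(a,b)=q(a,x)=q(c,x)$ for some $x$.

Write $\langle\!\langle a\rangle\!\rangle=1-[a]$ and $\langle\!\langle a,b\rangle\!\rangle=\langle\!\langle a\rangle\!\rangle\langle\!\langle b\rangle\!\rangle$. The **abstract Witt rings** are the rings
$$W(G)=\mathbb Z[G]\big/\big(1+[-1],\ \langle\!\langle a,b\rangle\!\rangle \text{ for } q(a,b)=0\big).$$
Square classes and quaternion algebras over a field $F$ give $W(F)$. Abstract Witt rings are equivalent to the special groups of [DM], and the torsion-free ones are equivalent to spaces of orderings [M1, M2].

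The **realization problem** goes back to the creation of these theories around 1980. It asks whether every abstract Witt ring, and every space of orderings, comes from a field (see [M1, M2, AM, GM]).

**Previous results.** Realizability is known for:

- Witt rings of elementary type (Kula [K]);
- finite spaces of orderings, and more generally those of finite chain length (Bröcker [B] and Craven [C2], with Marshall's structure theorem);
- spaces of stability index at most 1 (Craven [C1]);
- projective limits of finite reduced special groups (Astier–Mariano [AM]).

To my knowledge, no counterexample to either form of the problem was known. This account and the references are from memory.

**New results.** Let $\mathcal L$ be the language of rings with a predicate for the group $G$ of one-dimensional forms.

**Theorem A.**

1. *There is a countable space of orderings of stability index 2 that is not isomorphic to the space of any preordered field. Its Witt ring is neither isomorphic as a ring, nor elementarily equivalent in $\mathcal L$, to the Witt ring or reduced Witt ring of any field.*
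2. *There is a countable abstract Witt ring with $2=0$ and $I^3=0$ that is not isomorphic as a ring to the Witt ring of any field.*

By Craven's theorem, stability index 2 is the least possible.

**Theorem B.**

1. *The first-order $\mathcal L$-theory of Witt rings of fields is not finitely axiomatizable. Every finite part of it holds in some countable abstract Witt ring that is not isomorphic to the Witt ring of a field.*
2. *For every infinite regular cardinal $\kappa$, there are a field $F$ and an abstract Witt ring $R$ such that $R$ and $W(F)$ satisfy the same $L_{\infty\kappa}$-sentences of $\mathcal L$, but $R$ is not isomorphic as a ring to the Witt ring of any field.*

Here $L_{\infty\kappa}$ allows arbitrary conjunctions and quantification over fewer than $\kappa$ variables at once. In particular, no set of first-order axioms characterizes Witt rings of fields.

For the last result, let $A_t(F)\subset\mathbb Z[X]$ be the ideal of polynomials vanishing on $I_t$. Put
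$$P_n=\underbrace{X(X-2)(X+2)(X-4)(X+4)\cdots}_{n\text{ factors}},\qquad M_n=I_t^{\lceil n/2\rceil}I^{\lfloor n/2\rfloor},$$
with $P_0=1$ and $M_0=W(F)$. Let $e_n\ge0$ generate the annihilator of $M_n$ in $\mathbb Z$.

**Theorem C.** *For every field $F$,*
$$A_t(F)=\bigoplus_{n\ge0}\mathbb Z\cdot\frac{e_n}{\gcd(e_n,n!)}\,P_n .$$

The groups $G$ in our counterexamples are infinite. We do not decide the elementary type conjecture, which concerns finite $G$.

**Sources of ideas.** Section 3 was suggested by the Hausdorff property of the space of real places and by Bröcker's theorem on fans, although it uses neither. Lemma 1 is a form of Harrison's criterion. Lemma 5 uses Merkurjev's method of towers of function fields. The use of Kuratowski's free set theorem against representability follows Wehrung [W]. Mellor and Tressl [MT] proved an analogue of Theorem B(2) for real spectra of rings.

## 2. The ring determines the split symbols

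Call a quaternionic structure *bilinear* if $q$ is a bimultiplicative map into an $\mathbb F_2$-vector space $B$. All structures below are bilinear, including those of fields. Let $I\subset W(G)$ be the ideal generated by the $\langle\!\langle a\rangle\!\rangle$. Make $G\times B$ an abelian group by
$$(a,\alpha)(b,\gamma)=(ab,\ \alpha+\gamma+q(a,b)).$$

**Lemma 1.** *For a bilinear structure there is a homomorphism $w:I/I^3\to G\times B$ with*
$$w([a]-1)=(a,0),\qquad w(\langle\!\langle a,b\rangle\!\rangle)=(1,q(a,b)).$$
*Its first coordinate induces $I/I^2\cong G$. A ring isomorphism between the Witt rings of two bilinear structures induces an isomorphism of their groups that preserves $-1$ and the relation $q(a,b)=0$.*

*Proof.* The augmentation ideal $\hat I\subset\mathbb Z[G]$ is free on the elements $[a]-1$ with $a\ne1$. So the first formula defines $w$ on $\hat I$. The second formula follows from
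$$\langle\!\langle a,b\rangle\!\rangle=\langle\!\langle a\rangle\!\rangle+\langle\!\langle b\rangle\!\rangle-\langle\!\langle ab\rangle\!\rangle. \tag{1}$$
Multiplying (1) by $\langle\!\langle c\rangle\!\rangle$ and using bilinearity shows that $w$ kills $\hat I^3$. Hence $w$ kills the ideal $\mathfrak k$ generated by the $\langle\!\langle a,b\rangle\!\rangle$ with $q(a,b)=0$.

Since $(1+[-1])\langle\!\langle c\rangle\!\rangle=\langle\!\langle c,-c\rangle\!\rangle$, the kernel of $\mathbb Z[G]\to W(G)$ is $\mathbb Z(1+[-1])+\mathfrak k$. Thus $I=\hat I/\mathfrak k$, and $w$ descends.

By (1), $a\mapsto\langle\!\langle a\rangle\!\rangle$ is a surjective homomorphism $G\to I/I^2$. The first coordinate of $w$ inverts it. It sends $-1$ to $2$, and $q(a,b)=0$ holds exactly when $\langle\!\langle a,b\rangle\!\rangle\in I^3$. Finally, $I$ is the only ideal of index 2, so every ring isomorphism preserves it. ∎

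## 3. A space of orderings that comes from no field

We recall the definition from [M2]. Let $X$ be a nonempty set, and let $G\subset\{\pm1\}^X$ be a group that contains $-1$ and separates points. Regard points as characters of $G$, and put
$$D(a,b)=\{c\in G: c(x)\in\{a(x),b(x)\}\text{ for all }x\in X\}.$$
Then $(X,G)$ is a **space of orderings** if:

- **(O1)** Every character $\chi$ with $\chi(-1)=-1$ whose kernel is closed under $D$ belongs to $X$.
- **(O2)** If $b\in D(a_1,c)$ and $c\in D(a_2,a_3)$, then $b\in D(d,a_3)$ for some $d\in D(a_1,a_2)$.

We use the following standard facts [M1, M2]. One-point spaces, finite direct sums and group extensions are spaces of orderings. Each space has a bilinear quaternionic structure, in which $q(a,b)\in\mathbb F_2^X$ is the indicator function of $\{a=b=-1\}$. Its Witt ring is the subring of $\mathbb Z^X$ generated by $G$. A proper preordering $T$ of a field gives a space $(X_T,F^*/T^*)$, and $T=\sum F^2$ gives the reduced Witt ring.

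### A law that holds in fields

A **cut** is a pair $a,b\in G\setminus\{1\}$ with $q(a,b)=0$. It partitions $X$ into a left part $L=\{a=-1\}$, a right part $R=\{b=-1\}$, and the remaining middle part $M$.

For every cut in the space of a preordered field, there is $t\in F$ with
$$t<0\text{ on }L,\qquad 0<t<1\text{ on }M,\qquad t>1\text{ on }R. \tag{2}$$
Indeed, $a$ is positive at every ordering containing $T$ and $ab$. By the Artin–Schreier theorem, $a\in T+abT$, so $1=as+bs'$ with $s,s'\in T$. Both $s$ and $s'$ are nonzero because $a,b\notin T$. Take $t=as$. Note that $t\ne\frac12$, since $L\neq\emptyset$.

A **block** consists of points $y_1,y_2,y_3,z_1,z_2,z_3$ such that

- $y_1z_1=y_2z_2=y_3z_3$ as characters, and
- $y_1,y_2,y_3$ lie respectively in the left, middle and right parts of some cut.

**Proposition 2.** *In the space of a preordered field, for every cut $(L,M,R)$ there is $h\in G$ such that no block satisfies either of the following:*

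- *for all $i$: $\ y_i\in M$, $\ h(y_i)=1$, $\ z_i\in L$;*
- *for all $i$: $\ y_i\in M$, $\ h(y_i)=-1$, $\ z_i\in R$.*

*Proof.* Choose $t$ as in (2), and let $h$ be the class of $2t-1$. Suppose that such a block exists. In the second case, replace $t$ by $1-t$. In either case we then have $\frac12<t<1$ at every $y_i$, and $t<0$ at every $z_i$.

Apply (2) to the cut in the definition of a block. This gives $u\in F$ with $u<0$ at $y_1$, $0<u<1$ at $y_2$, and $u>1$ at $y_3$. After possibly replacing $u$ by $1-u$ and exchanging the indices 1 and 3, we have $\frac12<u<1$ at $y_2$. Put
$$f=(4t-3)^2+(4u-3)^2-2.$$
At $y_2$ both squares are less than 1, so $f<0$. At each of $y_1,z_1,z_2$ one of the squares exceeds 9, so $f>0$. This contradicts $y_1z_1=y_2z_2$. ∎

### The example

Let $X$ consist of three points $\ell,m,r$ together with disjoint six-element sets
$$Z_n=\{y_{n,i},\,z_{n,i}: i=1,2,3\},\qquad n\ge1.$$
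Define a retraction $\pi:X\to\{\ell,m,r\}$ by
$$\pi(y_{n,i})=m,\qquad \pi(z_{n,i})=\begin{cases}\ell& n\text{ odd},\\ r& n\text{ even}.\end{cases}$$
Let $G$ be the countable group of functions $g:X\to\{\pm1\}$ such that

- **(i)** for each $n$, the product $g(y_{n,i})g(z_{n,i})$ is independent of $i$;
- **(ii)** $g=g\circ\pi$ outside a finite set.

### Proof of Theorem A(1)

*The pair $(X,G)$ is a space of orderings.* The functions on $Z_n$ satisfying (i) make $Z_n$ a space of orderings of stability index 2. It is the extension, by a group of order 2, of the direct sum of three points. Let $X_N$ be the direct sum of $\{\ell\},\{m\},\{r\},Z_1,\dots,Z_N$.

Let $G_N\subset G$ consist of the functions with $g=g\circ\pi$ on $Z_n$ for all $n>N$. Restriction identifies $G_N$ with the group of $X_N$. Every point of $X$ agrees on $G_N$ with a point of $X_N$. Hence the relation $D$ on $G_N$ is the same whether computed on $X$ or on $X_N$. Since $G=\bigcup G_N$, the group $G$ separates points and (O2) holds.

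A character $\chi$ as in (O1) restricts on $G_N$ to a point $x_N\in X_N$. The map $X_{N+1}\to X_N$ that is $\pi$ on $Z_{N+1}$ and the identity elsewhere sends $x_{N+1}$ to $x_N$. If some $x_N$ lies in a set $Z_n$, all later terms equal it. Otherwise all the $x_N$ are equal. So $\chi\in X$, proving (O1).

Every set $\{g_1=\dots=g_k=1\}$ can be defined by two elements of $G$, because this holds in each $X_N$. By (i), the set $\{y_{1,1}\}$ needs two. So the stability index is 2.

*The conclusion of Proposition 2 fails.* Each $Z_n$ is a block: use the cut with left part $\{y_{n,1},z_{n,1}\}$ and right part $\{y_{n,3},z_{n,3}\}$. Now consider the cut
$$L=\pi^{-1}(\ell),\qquad M=\pi^{-1}(m),\qquad R=\pi^{-1}(r).$$
For any $h\in G$, we have $h(y_{n,i})=h(m)$ for all large $n$. Choose such an $n$, odd if $h(m)=1$ and even otherwise. Then $Z_n$ is a block of the forbidden kind. So $(X,G)$ is not the space of a preordered field.

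*The assertions about rings.* If $W(F)$ is torsion-free, it equals the reduced Witt ring of $F$. It therefore suffices to consider reduced Witt rings.

We have $c\in D(a,b)$ exactly when $q(ac,bc)=0$. By Lemma 1 and (O1), a ring isomorphism would induce an isomorphism of spaces, which we have excluded.

For elementary equivalence, let $g,g'\in G$ and put $e=(1+g)(1+g')$. The set $\{g=g'=1\}$ is a single point $x$ exactly when $e\ne0$ and $fe=\pm e$ for all $f\in G$. The sign is then $f(x)$. So Proposition 2, restricted to blocks made of such points, is a first-order $\mathcal L$-sentence true in every reduced Witt ring of a field. Every point of every $Z_n$ has this form, so the sentence fails in our example. ∎

## 4. Rich alternating maps

From now until Section 6, the element $-1$ is the identity of $G$, and we write $G$ additively as an $\mathbb F_2$-space $V$. We consider alternating bilinear maps $\beta:V\times V\to B$.

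A field $F$ containing $\sqrt{-1}$ gives such a map. Here $V_F=F^*/F^{*2}$, and $B_F\subset\operatorname{Br}F$ is the subgroup generated by quaternion algebras.

A **problem** is a pair $(U,\phi)$, where $U\subset V$ is a subspace and $\phi:U\to B$ is linear. A **solution** is a vector $x\in V\setminus U$ such that $\beta(x,u)=\phi(u)$ for all $u\in U$.

Let $\kappa$ be an integer $\ge3$ or an infinite regular cardinal. Call $\beta$ **$\kappa$-rich** if $\dim B\ge\kappa$ and every problem with $\dim U<\kappa$ has a solution.

We build rich maps by the following **closing procedure**. In one round, well-order all current problems of dimension less than $\kappa$ and solve them in successive extensions, taking unions at limits. Perform $\max(\kappa,\aleph_0)$ rounds. By regularity, every problem of dimension less than $\kappa$ in the union is already present at the start of some round, and so has a solution.

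**Lemma 3.** *A 3-rich map is a quaternionic structure. Its Witt ring satisfies $2=0$ and $I^3=0$. It equals $\mathbb F_2\oplus I$, where $I=V\times B$ with operations*
$$(a,\alpha)+(b,\gamma)=(a+b,\ \alpha+\gamma+\beta(a,b)),\qquad (a,\alpha)(b,\gamma)=(0,\beta(a,b)),$$
*and $[a]=1+(a,0)$.*

*Proof.* Axioms (Q1) and (Q2) are clear. In (Q3), richness supplies $x$ if $a$ and $c$ are independent. If $a=0$ or $c=0$, take $x=0$. If $a=c$, take $x=b$.

We have $2=1+[-1]=0$, and hence $\langle\!\langle c\rangle\!\rangle^2=0$. If $\beta(a,b)=\beta(a,x)$, then
$$\langle\!\langle a,b\rangle\!\rangle-\langle\!\langle a,x\rangle\!\rangle=[x]\langle\!\langle a,b+x\rangle\!\rangle=0.$$
By (Q3), the element $\langle\!\langle a,b\rangle\!\rangle$ therefore depends only on $\beta(a,b)$.

For each $c\neq0$, richness gives $\beta(c,V)=B$. So every $\langle\!\langle a,b\rangle\!\rangle$ equals some $\langle\!\langle c,d\rangle\!\rangle$ and is killed by $\langle\!\langle c\rangle\!\rangle$. This proves $I^3=0$.

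Fix $c\ne0$. By (1), every element of $I^2$ now has the form $\langle\!\langle c,d\rangle\!\rangle$. Hence $w$ maps $I^2$ bijectively onto $B$, and $I$ bijectively onto $V\times B$. The formulas follow from Lemma 1. ∎

**Lemma 4.** *For infinite $\kappa$, any two $\kappa$-rich maps are $L_{\infty\kappa}$-equivalent, and so are their Witt rings.*

*Proof.* We use the standard back-and-forth criterion [D]. It suffices to give a nonempty family of partial isomorphisms in which each member extends, in either direction, over any set of fewer than $\kappa$ elements.

Call a pair of subspaces $(U,C)$ of $(V,B)$ *small* if both have dimension less than $\kappa$ and $\beta(U,U)\subset C$. Take all isomorphisms between small pairs of the two maps $\beta$ and $\beta'$.

Let $\theta$ be defined on $(U,C)$, and let $(U_1,C_1)$ be a larger small pair. Since $\dim B'\ge\kappa$, we can extend $\theta$ to a linear injection on $C_1$. Then adjoin a basis of $U_1$ over $U$, one vector at a time. If $\theta$ is defined on $U_2$ and $v$ is the next vector, send $v$ to a solution of the problem
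$$\theta u\longmapsto\theta\beta(v,u)\qquad(u\in U_2).$$
The other direction is symmetric. By Lemma 3, these maps induce a family of the same kind for the Witt rings. ∎

**Lemma 5.** *For infinite $\kappa$, there is a field $F\supset\mathbb C$ whose quaternion map is $\kappa$-rich.*

*Proof.* Let $K(A)$ be the function field of the Severi–Brauer variety of a central simple $K$-algebra $A$. Then $K$ is algebraically closed in $K(A)$. By Amitsur's theorem [A], the kernel of $\operatorname{Br}K\to\operatorname{Br}K(A)$ is generated by $[A]$. By transfinite iteration, every subgroup of $\operatorname{Br}K$ is the exact kernel for some extension in which $K$ is algebraically closed.

Let $(U,\phi)$ be a problem over $K\supset\mathbb C$. Apply this fact to the rational function field $K(x)$ and the subgroup
$$H=\{(x,u)+\phi(u):u\in U\}\subset\operatorname{Br}K(x).$$
Call the resulting field $K'$. The residue of $(x,u)+\phi(u)$ at $x=0$ is $u$, so $H\cap\operatorname{Br}K=0$. Thus $V_K\to V_{K'}$ and $B_K\to B_{K'}$ are injective. The class of $x$ lies outside $V_K$ and solves the problem.

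Start with $\mathbb C(x_i:i<\kappa)$. Taking residues shows that the classes $(x_0,x_i)$ with $i>0$ are independent, so $\dim B\ge\kappa$. Now apply the closing procedure. ∎

## 5. Rich maps that come from no field

### A second law that holds in fields

For an index set $\Omega$, consider the following property.

**$(\Delta_\Omega)$** *Let $a_i,b_i\in V\setminus\{0\}$ for $i\in\Omega$, with the $a_i$ distinct and $\beta(a_i,b_i)=0$. Then there are $c_{ij}=c_{ji}\in V$ such that, for all distinct $i,j,k$,*
$$\beta(c_{ij}+a_i,\ a_i+a_j)=0,\qquad \beta(c_{ij}+b_i,\ b_i+b_j)=0, \tag{3}$$
$$\beta(c_{ij}+c_{ik},\ c_{ik}+c_{jk})=0. \tag{4}$$

**Lemma 6.** *Every field containing $\sqrt{-1}$ satisfies $(\Delta_\Omega)$ for every $\Omega$.*

*Proof.* The algebra $(a_i,b_i)$ splits, so $a_ix^2+b_iy^2=1$ has a solution. Neither class is trivial, so $xy\ne0$. Thus there is $t_i$ in the class $a_i$ with $1-t_i$ in the class $b_i$. The $t_i$ are distinct. Let $c_{ij}$ be the class of $t_i-t_j$.

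If nonzero elements satisfy $u+v+z=0$, then $(-u/v)+(-z/v)=1$, so $(uv,vz)$ splits. Apply this to the three triples
$$(t_i-t_j,\,-t_i,\,t_j),\quad (t_i-t_j,\,1-t_i,\,t_j-1),\quad (t_i-t_j,\,t_k-t_i,\,t_j-t_k).\qquad∎$$

### The free construction

**Proposition 7.** *Let $|\Omega|=2\kappa^4+2$ if $\kappa$ is finite, and $|\Omega|=\kappa^{++}$ if $\kappa$ is infinite. There is a $\kappa$-rich map that violates $(\Delta_\Omega)$. It is countable if $\kappa$ is finite.*

*Proof.* **Construction.** Let $V_0$ have basis $a_i,b_i$ for $i\in\Omega$. Start with the natural alternating map to
$$B_0=\Lambda^2V_0/\langle a_i\wedge b_i:i\in\Omega\rangle .$$
Then $\dim B_0\ge\kappa$.

To solve a problem $(U,\phi)$ in $(V,B,\beta)$, put
$$V'=V\oplus\mathbb F_2x,\qquad B'=(B\oplus V)/\{(\phi(u),u):u\in U\}.$$
Extend $\beta$ by letting $\beta(x,v)$ be the class of $(0,v)$ for $v\in V$. Then $B$ embeds in $B'$, and $x$ solves the problem. Moreover, $\beta(x,v)\in B$ only if $v\in U$.

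Apply the closing procedure using these extensions. The result is $\kappa$-rich, and is countable if $\kappa$ is finite.

List the adjoined vectors in order as $x_\xi$. Let $(V_\xi,B_\xi)$ be the structure just before $x_\xi$ is adjoined, and let $U_\xi\subset V_\xi$ be the subspace in its problem. Thus $\dim U_\xi<\kappa$. The vectors $a_i,b_i,x_\xi$ form a basis of the final space $V$. The **leading index** of $y\notin V_0$ is the largest $\xi$ such that $x_\xi$ occurs in $y$. By construction:
$$\text{if $y$ has leading index $\xi$, $\ v\in V_\xi$ and $\beta(y,v)=0$, then $v\in U_\xi$.} \tag{5}$$

**Consequences of the law.** Suppose that elements $c_{ij}$ satisfy (3) and (4) for the basis vectors $a_i,b_i$.

We claim that $c_{ij}\notin V_0$. Otherwise put $v=c_{ij}+a_i$. By (3), $v\wedge(a_i+a_j)$ is a sum of terms $a_k\wedge b_k$. No $b_k$ can occur in $v$, since it would produce both $b_k\wedge a_i$ and $b_k\wedge a_j$. Hence $v\wedge(a_i+a_j)=0$, which gives $c_{ij}\in\{a_i,a_j\}$. Symmetrically $c_{ij}\in\{b_i,b_j\}$, a contradiction.

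Let $\xi_{ij}$ be the leading index of $c_{ij}$. From (3), (4) and (5) we obtain
$$a_i+a_j,\ \ b_i+b_j\in U_{\xi_{ij}}, \tag{6}$$
$$\xi_{ik},\xi_{jk}<\xi_{ij}\ \Longrightarrow\ c_{ik}+c_{jk}\in U_{\xi_{ij}}. \tag{7}$$

**The case of finite $\kappa$.** Let $f(ij)$ be the set of $k$ such that $a_k+a_l\in U_{\xi_{ij}}$ for some $l\ne k$. The span of these vectors has a basis consisting of fewer than $\kappa$ of them. Hence $|f(ij)|<2\kappa$.

Choose a random sequence of $\kappa$ distinct elements of $\Omega$. For three given positions, the probability that the third element lies in $f$ of the first two is less than $2\kappa/(|\Omega|-2)=\kappa^{-3}$. There are fewer than $\kappa^3$ triples of positions. So some $S\subset\Omega$ of size $\kappa$ satisfies $k\notin f(ij)$ for all distinct $i,j,k\in S$.

By (6), the indices $\xi_{ij}$ for distinct pairs in $S$ are distinct. Relabel so that $\xi_{12}$ is the largest. By (6) and (7), $U_{\xi_{12}}$ contains
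$$a_1+a_2,\qquad b_1+b_2,\qquad c_{1k}+c_{2k}\quad(k\in S\setminus\{1,2\}).$$
The first two are independent vectors of $V_0$. The others have the pairwise distinct leading indices $\max(\xi_{1k},\xi_{2k})$. So these $\kappa$ vectors are independent, contradicting $\dim U_{\xi_{12}}<\kappa$.

**The case of infinite $\kappa$.** Define supports $s(v)\subset\Omega$ recursively. Put $s(a_i)=s(b_i)=\{i\}$ and $s(x_\xi)=\bigcup_{u\in U_\xi}s(u)$. For a general vector, take the union of the supports of the basis vectors occurring in it. By regularity, every support has size less than $\kappa$. By (6), $i,j\in s(x_{\xi_{ij}})$.

We now use Kuratowski's argument. Take disjoint sets $\Omega_0,\Omega_1\subset\Omega$ of sizes $\kappa$ and $\kappa^+$. By cardinality we can choose, in this order:

- $k\in\Omega\setminus(\Omega_0\cup\Omega_1)$ outside all $s(c_{ij})$ with $i\in\Omega_0$ and $j\in\Omega_1$;
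- $j\in\Omega_1$ outside all $s(c_{ik})$ with $i\in\Omega_0$;
- $i\in\Omega_0$ outside $s(c_{jk})$.

Calling these indices $1,2,3$, we have
$$3\notin s(c_{12}),\qquad 2\notin s(c_{13}),\qquad 1\notin s(c_{23}). \tag{8}$$
It follows that, among $c_{12},c_{13},c_{23}$, the basis vector $x_{\xi_{ij}}$ occurs only in $c_{ij}$. In particular, the three leading indices are distinct. Since (8) is symmetric, we may assume that $\xi_{12}$ is the largest.

By (7), $c_{13}+c_{23}\in U_{\xi_{12}}$. The vector $x_{\xi_{13}}$ occurs in this sum. Therefore
$$3\in s(x_{\xi_{13}})\subset s(x_{\xi_{12}})\subset s(c_{12}),$$
contradicting (8). ∎

### Proofs of Theorems A(2) and B

Let $R_\kappa$ be the Witt ring of the map in Proposition 7. By Lemma 3, it is an abstract Witt ring with $2=0$ and $I^3=0$.

Suppose that $R_\kappa\cong W(K)$ as rings. Then $2=0$ in $W(K)$, so $K$ contains $\sqrt{-1}$. Property $(\Delta_\Omega)$ involves only the group $V$ and the relation $\beta(a,b)=0$. Lemmas 1 and 6 therefore contradict Proposition 7. Thus **no $R_\kappa$ is the Witt ring of a field**. Taking $\kappa=3$ proves Theorem A(2).

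For infinite $\kappa$, Lemmas 4 and 5 show that $R_\kappa$ is $L_{\infty\kappa}$-equivalent to the Witt ring of a field. This proves Theorem B(2).

Finally, let $\psi$ be a first-order $\mathcal L$-sentence true in all Witt rings of fields. The formulas of Lemma 3 translate $\psi$ into a sentence $\psi^*$ about 3-rich maps. By Lemmas 4 and 5, $\psi^*$ holds in every $\aleph_0$-rich map.

For finite $n$, being $n$-rich is a first-order condition. These conditions get stronger with $n$, and together they express $\aleph_0$-richness. By compactness, there is $n\ge3$ such that every $n$-rich map satisfies $\psi^*$. So the countable ring $R_n$ satisfies $\psi$.

For finite $\Omega$, the statement "if $2=0$, then $(\Delta_\Omega)$" is a first-order $\mathcal L$-sentence, because $\beta(a,b)=0$ is equivalent to $\langle\!\langle a,b\rangle\!\rangle=0$. It holds for all fields, and for $|\Omega|=2n^4+2$ it fails in $R_n$. Hence $\psi$ does not axiomatize the theory. This proves Theorem B(1). ∎

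## 6. Proof of Theorem C

We use Pfister's theorem [P] that the ideal $I_t$ is generated by the torsion forms $p=\langle\!\langle s\rangle\!\rangle$, with $s$ a nonzero sum of squares. Thus every element of $I_t$ is a sum of elements
$$y=(1-u)p,\qquad u=\langle\!\langle b\rangle\!\rangle,\quad b\in F^* .$$
Here $p^2=2p$ and $u^2=2u$.

Define operators on $\mathbb Z[X]$ by $Ef(X)=f(X+2)$ and $\delta=(E-1)/2$. Extend them linearly to $W(F)[X]$. Then
$$f(X+y)=\big(1+y\delta+puE^{-1}\delta^2\big)f(X).$$
It suffices to check this over $\mathbb Z[p,u]/(p^2-2p,\,u^2-2u)$, which embeds in $\mathbb Z^4$ by evaluating $p,u$ at $0,2$. At $(p,u)=(0,0),(0,2),(2,0),(2,2)$, the operator on the right is respectively $1,1,E,E^{-1}$, as required.

Put $\gamma_{l,j}(f)=(\delta^{l+j}f)(-2j)$ for $0\le j\le l$. Composing translations and setting $X=0$ gives
$$f(y_1+\dots+y_N)=\sum_{T\subset S\subset\{1,\dots,N\}}\gamma_{|S|,|T|}(f)\prod_{i\in S\setminus T}y_i\prod_{i\in T}p_iu_i. \tag{9}$$

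We claim that
$$f\in A_t(F)\iff \gamma_{l,j}(f)\,I_t^lI^j=0\ \text{ for all }0\le j\le l. \tag{10}$$
Sufficiency follows from (9).

For necessity, fix $l$ and induct on $j$. In (9), take $N=l$ and $u_i=0$ for $i>j$. Since $f$ vanishes on every subsum of the $y_i$, inclusion–exclusion shows that the terms with $S=\{1,\dots,l\}$ sum to zero. Those with $|T|<j$ vanish by induction. What remains is
$$\gamma_{l,j}(f)\,p_1\cdots p_l\,u_1\cdots u_j=0.$$
These products generate the ideal $I_t^lI^j$, which proves (10).

Now write $f=\sum c_mP_m$ with $c_m\in\mathbb Z$, and put $n=l+j$. We have
$$P_m=2^m\,m!\binom{X/2+\lfloor (m-1)/2\rfloor}{m}.$$
Hence $\gamma_{l,j}(P_m)=0$ for $m<n$, while for $m\ge n$,
$$\gamma_{l,j}(P_m)=2^{m-n}\,m!\binom{\lfloor (m-1)/2\rfloor-j}{m-n}. \tag{11}$$
If $m>n$, the upper entry is nonnegative, and the binomial coefficient vanishes unless $l\ge\lfloor m/2\rfloor+1$.

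For $(l,j)=(\lceil n/2\rceil,\lfloor n/2\rfloor)$, this gives $\gamma_{l,j}(f)=n!\,c_n$. By (10), $f\in A_t(F)$ therefore implies $n!\,c_nM_n=0$ for all $n$.

Conversely, suppose that $m!\,c_mM_m=0$ for all $m$. Whenever (11) is nonzero, we have $l\ge\lceil m/2\rceil$. Since $2\in I$ and $I_t\subset I$,
$$2^{m-n}I_t^lI^j\subset I_t^lI^{m-l}\subset M_m .$$
So each $c_m\gamma_{l,j}(P_m)$ kills $I_t^lI^j$, and $f\in A_t(F)$ by (10).

Thus $f\in A_t(F)$ exactly when $e_n\mid n!\,c_n$ for every $n$. ∎

For a nonreal field we have $I_t=I$, so this also determines the full annihilator ideal: $f$ vanishes on $W(F)$ exactly when both $f(X)$ and $f(X+1)$ lie in $A_t(F)$.
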